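\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\st}{\mathrm{st}}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\Proj}{Proj}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\title{A Baily--Borel compactification for strata of abelian differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Abelian differential, Flat surface, Strata, Modular form, Complete curve}

\begin{document}

\begin{abstract}
Call modular form on a stratum of holomorphic abelian differentials a homogeneous holomorphic function which stays bounded when cylinders become infinitely long. We prove that, for every component of every stratum, the modular forms satisfy a Koecher principle and form a finitely generated ring. This ring defines a projective compactification in which all other degenerations, including the collisions of zeros, are confined to codimension two. Consequently, any finite set of translation surfaces in one component lies on a complete curve along which the zeros never meet and all singular fibres are irreducible with one node. Whether singular fibres can be avoided altogether in large genus remains open. The forms are built by induction, by cutting out the small part of a degenerating flat surface and completing it with poles of prescribed orders and residues.
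\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

An abelian differential $\omega$ on a compact Riemann surface defines a flat metric with conical points at its zeros. The differentials whose zeros have given orders form a \emph{stratum}. Even up to scale, strata are not compact, and there are two ways to leave them. A cylinder of the surface may become infinitely long, or a part of the surface may become infinitely smaller than the rest, as happens when two zeros collide.

For flat tori only the first degeneration occurs. The homogeneous holomorphic functions which stay bounded along it are the classical modular forms. Their ring $\CC[g_2,g_3]$ compactifies the moduli space. The theorem of Baily and Borel \cite{BB} extends this picture to Hermitian locally symmetric spaces. The boundary it produces is small, and this is the classical source of complete curves through a general point of $\mathcal M_g$.

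Strata are not locally symmetric, and their two standard compactifications do not play this role. The space of multi-scale differentials \cite{BCGGM} is projective, but every type of degeneration is a divisor in it. The space of \cite{MW}, which remembers only the largest part of a degenerating surface, has a smaller boundary but is in general not algebraic \cite{CW}.

This article answers the following question.
\begin{center}
\emph{Does a stratum carry enough modular forms to be compactified by them,\\ and which degenerations can a complete curve through a given surface avoid?}
\end{center}

\subsection{Definitions and main results}
Let $\mu=(a_1,\dots,a_n;-b_1,\dots,-b_p)$ be a partition of $2g-2$ with $n\geq1$ and $a_i,b_j\geq1$, such that
\[\chi(\mu):=2g-2+n+p>0.\]
We denote by $\HH(\mu)$ the stratum of differentials of type $\mu$ with labelled zeros and poles, and by $\PP\HH(\mu)$ its quotient by $\CC^\ast$. The \emph{systole} $\sys(\omega)$ is the length of the shortest saddle connection of $\omega$. A holomorphic function $f$ on $\HH(\mu)$ has \emph{weight} $k$ if $f(\lambda\omega)=\lambda^{-k}f(\omega)$ for all $\lambda\in\CC^\ast$.

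Suppose first that $p=0$, and let $\HH$ be a connected component of $\HH(\mu)$. The \emph{stable stratum} $\HH^{\st}$ is obtained by adding the limits in which some cylinders have become infinite. Its points are pointed stable curves $(X,z_1,\dots,z_n)$ with a section of the dualizing sheaf whose divisor is $\sum a_iz_i$. Such a section has simple poles at all the nodes. We call $\HH^{\st}\setminus\HH$ the \emph{nodal locus}.

A \emph{modular form} of weight $k$ is a function of weight $k$ on $\HH$ which is locally bounded near every point of $\HH^{\st}$. We write $R(\HH)$ for the graded ring of modular forms of weights $k\geq0$.

\begin{thm}\label{thm:BB}
Let $\HH$ be a connected component of a stratum of holomorphic differentials of genus $g\geq2$.
\begin{itemize}
\item[i)] Every modular form $f$ of weight $k$ satisfies $|f|\leq C\sys^{-k}$ for some constant $C$.
\item[ii)] The ring $R(\HH)$ is finitely generated. The projective variety $Y=\Proj R(\HH)$ is normal and contains $\PP\HH^{\st}$ as a dense open subset.
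\item[iii)] The complement $Y\setminus\PP\HH^{\st}$ has codimension two and lies in the closure of the nodal locus.
\end{itemize}
\end{thm}

The proof is an induction which involves meromorphic differentials in an essential way. For any $\mu$, let $M(\mu)$ be the coarse moduli space of projectivized multi-scale differentials. The components of such a differential are sorted into levels according to their size. The \emph{vertical boundary} $V\subset M(\mu)$ is the locus where there are at least two levels. The \emph{bottom differential} is the differential on the normalization of the lowest level. It is defined up to a scalar.

\begin{thm}\label{thm:main}
Let $\HH(\mu)$ be a nonempty stratum of holomorphic or meromorphic differentials, with $\mu$ as above.
\begin{itemize}
\item[i)] There exist functions $f_0,\dots,f_m$ of a common weight $k\geq1$ and a constant $C$ such that
\begin{equation}\label{eq:corona}
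C^{-1}\sys^{-k}\leq\max_j|f_j|\leq C\sys^{-k}\qquad\text{on }\HH(\mu).
\end{equation}
\item[ii)] There is a birational morphism $\pi\colon M(\mu)\to Y(\mu)$ onto a normal projective variety which contracts an irreducible curve if and only if the bottom differential is constant, up to scale, on a dense open subset of this curve. It restricts to an open embedding of $M(\mu)\setminus V$.
\end{itemize}
\end{thm}

\subsection{Applications}
We give one application to complete curves and one to analytic objects on strata.

\smallskip
\paragraph{\bf Complete curves.}
It is not known whether some projectivized stratum of holomorphic differentials contains a complete curve, see \cite[Section 6.2]{CY2}. Mullane \cite{Mu} has shown that this requires $\sum a_i(a_i+2)/(a_i+1)>12$, and hence $g\geq6$. Teichm\"uller curves are complete in $\PP\HH^{\st}$ (see \cite{CM}), but there are only countably many of them. We show that curves with this property pass through all points.

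\begin{prop}\label{prop:curves}
Let $\HH$ be as in Theorem~\ref{thm:BB}.
\begin{itemize}
\item[i)] Every finite subset of $\PP\HH$ lies on an irreducible complete curve of $\PP\HH^{\st}$ whose singular fibres are irreducible with exactly one node.
\item[ii)] An irreducible complete subvariety of $\PP\HH^{\st}$ which meets the nodal locus has dimension at most one.
\end{itemize}
\end{prop}

By \cite{Mu}, the singular fibres in i) cannot be removed when $g\leq5$. We do not decide whether $\PP\HH$ itself contains a complete curve in large genus. By Theorem~\ref{thm:BB}, this amounts to asking whether some curve of $Y$ misses the closure of the nodal locus.

\smallskip
\paragraph{\bf Algebraicity.}
Although the stable stratum is not compact, it satisfies analogues of the theorems of Liouville and Chow. No growth condition is needed where zeros collide.

\begin{prop}\label{prop:chow}
Every holomorphic function on $\PP\HH^{\st}$ is constant, every meromorphic function is rational, and every closed analytic hypersurface is algebraic.
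\end{prop}

\subsection{Relation to other work}
Some strata of small genus are known to be complements of discriminants in graded deformation spaces of curve singularities, see \cite{LM} for genus three. Chen and Yu \cite{CY1} extend this description to the loci of an arbitrary stratum attached to a fixed Gorenstein singularity with $\mathbb G_m$-action. Theorem~\ref{thm:BB} gives a single graded ring for a whole component, in any genus. Our method is different and does not produce explicit generators.

The multi-scale spaces are constructed in \cite{BCGGM}, and their projectivity is proved in \cite{CCM,CGHMS}. Divisors along which two zeros merge were shown to be extremal in \cite{Gh,Ch} by means of Teichm\"uller curves. Here they are contracted, together with the rest of the vertical boundary. Numerical information does not suffice for this: Keel \cite{Ke} found nef and big line bundles on $\overline{\mathcal M}_{g,n}$ which are not semiample in characteristic zero.

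Gendron \cite{Ge} applied the maximum principle to short saddle connections to prove that unprojectivized strata contain no complete curve. Lemma~\ref{lem:psh} refines this idea. The construction of meromorphic differentials by attaching polar parts of prescribed orders and residues comes from Boissy \cite{Bo} and Gendron--Tahar \cite{GT}. The algebraic part of the proof follows the strategy of \cite{Ke}, with Birkar's criterion \cite{Bi} in place of the Frobenius morphism.

\subsection{Organization of this article}
The bottom differentials span a line bundle $N$ on $M(\mu)$, and Theorem~\ref{thm:main} says essentially that $N$ is semiample. The periods of short saddle connections show that $N$ is nef and that its positivity fails only along $V$. Near a component of $V$, we complete the small part of the surface to a meromorphic differential of lower complexity. By induction, this gives sections of $N$ on a full neighbourhood of the component. Having sections to all orders is what allows us to glue them and to extend them to $M(\mu)$.

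Section~\ref{sec:tools} collects the tools. Section~\ref{sec:num} studies the intersection numbers of $N$. Both theorems are proved in Section~\ref{sec:forms}, and the applications in Section~\ref{sec:appl}.

\subsection{Conventions}
We work over $\CC$. Varieties may be disconnected. On projective schemes we identify analytic and algebraic coherent sheaves. We write $A\asymp B$ if $A/B$ is bounded above and below by positive constants. A line bundle is \emph{semiample} if some positive power is generated by its global sections.

\section{Toolbox}\label{sec:tools}

We first recall the local structure of $M=M(\mu)$. We then attach a plurisubharmonic function to the short saddle connections, and finish with two criteria for semiampleness.

\subsection{Multi-scale differentials}\label{sec:ms}
We use the following facts from \cite{BCGGM}, and from \cite{CCM,CGHMS} for projectivity.

The space $M$ is a normal projective variety, underlying a smooth orbifold, in which $\PP\HH(\mu)$ is open and dense. A point of $M$ consists of a pointed stable curve whose components are distributed into levels $0,\dots,L$, a nonzero differential on each component, and a finite amount of further data. The differentials are defined up to one scalar per level. We number the levels from the top, so the bottom level is $L$.

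The differentials have the orders $\mu$ at the marked points, and no other zero or pole away from the nodes. A \emph{horizontal} node joins two branches of the same level and is a simple pole of both. A \emph{vertical} node joins two different levels. It has order $\kappa-1\geq0$ on the upper branch and order $-\kappa-1$ on the lower one.

Each point of $M$ is the centre of an orbifold chart $W$. This is a small polydisc whose coordinates include $t_1,\dots,t_L$ and one parameter $q_e$ for each horizontal node. It carries a family of pointed stable curves $(X_w)_{w\in W}$ with a relative differential $\omega$. The open stratum corresponds to the set $W^\circ$ where all $t_i$ and $q_e$ are nonzero. For suitable integers $\ell_i\geq1$, put
\[\tau_0=1,\qquad \tau_i=t_1^{\ell_1}\cdots t_i^{\ell_i}.\]
Then the following hold.
\begin{itemize}
\item[(a)] Near the level $i$ of $X_0$, away from the vertical nodes, $\omega/\tau_i$ is a meromorphic section of the relative dualizing sheaf. Its divisor consists of the marked sections, with the multiplicities $\mu$.
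\item[(b)] Near a vertical node joining levels $i<j$ there are coordinates $|u|,|v|<\varepsilon$, with $v$ on the lower branch, in which the family and the differential are
\begin{equation}\label{eq:neck}
uv=h,\qquad h^\kappa=\tau_j/\tau_i,\qquad \omega=\tau_j\,(v^{-\kappa}+r)\,\frac{dv}{v}.
\end{equation}
Here $h$ and $r$ are holomorphic functions on $W$, and we may assume that $|r|\varepsilon^\kappa<1$.
\end{itemize}
We always shrink $W$ as needed, and assume that $|t_i|<1$.

The vertical boundary $V$ is the union of divisors $D_\Gamma$, indexed by the enhanced graphs $\Gamma$ with two levels and no horizontal edge. The hyperplane $\{t_i=0\}$ corresponds to the graph obtained by merging the levels $<i$ and merging the levels $\geq i$. If $p=0$, then $M\setminus V$ is the union of the projectivized stable strata.

A lower vertex $\nu$ of $\Gamma$ has a signature $\mu_\nu$, which includes the poles at the nodes. Define the \emph{complexity} of $\Gamma$ by
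\[c(\Gamma)=\sum_{\nu\text{ lower}}\chi(\mu_\nu).\]
This is the absolute value of the Euler characteristic of the punctured lower part. By stability, $c(\Gamma)<\chi(\mu)$, and in a chart the complexity of $\{t_i=0\}$ is a strictly decreasing function of $i$. In particular, distinct divisors $D_\Gamma$ of the same complexity are disjoint. We write $V_c$ for the union of those of complexity $c$, and $V_{<c}$ for the union of those of smaller complexity.

\begin{lem}\label{lem:zero}
A component of a multi-scale differential which has poles at all its nodes contains a marked zero and a saddle connection.
\end{lem}

\begin{proof}
If its $s$ special points were all poles, its genus $g'$ would satisfy $2g'-2\leq-s$, which contradicts stability. So there is a zero. Stability also shows that the first homology of the complement of the poles, relative to the zeros, is nonzero. The flat metric on this complement is complete. Hence a homologically nontrivial path between zeros can be tightened to a concatenation of saddle connections.
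\end{proof}

The lemma applies to every component of a bottom level. Thus the signatures $\mu_\nu$ belong to the class of signatures fixed in the introduction.

\subsection{Short saddle connections}
Let $(X,\omega)$ be a finite disjoint union of differentials with signatures in this class. Let $Z$ and $P$ be its sets of zeros and poles, and let $d$ be the dimension of $H_1(X\setminus P,Z;\RR)$. The periods of a basis of this space are local coordinates on the corresponding product of strata.

Let $\lambda_j(\omega)$ be the least $\lambda$ such that the saddle connections of length at most $\lambda$ span a subspace of dimension at least $j$. We set
\[\Phi(\omega)=\sum_{j=1}^d\lambda_j(\omega)^{-2}.\]
This function is homogeneous of degree $-2$ and satisfies $\sys^{-2}\leq\Phi\leq d\sys^{-2}$.

\begin{lem}\label{lem:psh}
The function $\log\Phi$ is continuous and plurisubharmonic. Locally, there are finitely many systems of period coordinates $(z_1,\dots,z_d)$ such that, at each point, $\Phi=\sum|z_j|^{-2}$ for one of them.
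\end{lem}

\begin{proof}
For $\gamma\in H_1(X\setminus P,Z;\ZZ)$, let $\|\gamma\|$ be the least total length of a family of paths with ends in $Z$ representing $\gamma$. Tightening the paths writes $\gamma$ as a sum of saddle connections of lengths at most $\|\gamma\|$. So the $\lambda_j$ are the successive minima of $\|\cdot\|$. On any bounded neighbourhood of the zeros, nearby flat metrics are bi-Lipschitz equivalent with a constant close to $1$. It follows that the $\lambda_j$ are continuous, and that locally only finitely many classes realize them.

A basis of saddle connections, ordered by length, has periods $|z_j|\geq\lambda_j$. A basis chosen greedily gives equality for every $j$. This proves the second assertion.

A greedy basis at $\omega_0$ remains a basis of saddle connections near $\omega_0$. Therefore
\[\log\Phi\geq\log\sum|z_j|^{-2}\]
near $\omega_0$, with equality at $\omega_0$. The right-hand side is plurisubharmonic. So $\log\Phi$ satisfies the sub-mean inequality on all small circles centred at $\omega_0$ in complex lines.
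\end{proof}

\subsection{Semiampleness along a closed subset}
Let $N$ be a line bundle on a projective scheme. We say that $N$ is \emph{semiample along} a closed subset $A$ if it is semiample on every closed subscheme supported in $A$, reduced or not.

When $N$ is nef, its \emph{null locus} is the union of the irreducible subvarieties $Z$ of positive dimension with $N^{\dim Z}\cdot Z=0$.

\begin{thm}[Birkar \cite{Bi}]\label{thm:birkar}
Let $N$ be a nef line bundle on a projective scheme. There is a closed subscheme, supported on the null locus, such that $N$ is semiample if and only if its restriction to this subscheme is semiample.
\end{thm}

Semiampleness on two subschemes does not in general imply semiampleness on their union. The next lemma is a substitute, using thickenings, for the gluing results of \cite{Ke}.

\begin{lem}\label{lem:glue}
Suppose that $N$ is semiample along $A$ and along $B$. Suppose also that every irreducible curve in $B$ which has $N$-degree zero and meets $A$ is contained in $A$. Then $N$ is semiample along $A\cup B$.
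\end{lem}

\begin{proof}
Let $Z$ be a closed subscheme with support $A\cup B$, and let $I_A,I_B\subset\OO_Z$ be the radical ideals of $A$ and $B$. Choose $m$ with $I_A^mI_B^m=0$ and set $J=I_B^m$. By the Artin--Rees lemma, a large power $I$ of $I_A$ satisfies $I\cap J\subset I_A^mJ=0$. Let $A'$ and $B'$ be the subschemes defined by $I$ and $J$. A section on $Z$ is then the same as a pair of sections on $A'$ and $B'$ which agree on the scheme $A'\cap B'$.

After replacing $N$ by a power, there is a morphism $\varphi\colon B'\to T$ with $\varphi_\ast\OO_{B'}=\OO_T$ and $N|_{B'}=\varphi^\ast H$, where $H$ is ample. The fibres of $\varphi$ are connected and their curves have degree zero. By hypothesis, a fibre which meets $A$ is therefore contained in $A$. Thus $A\cap B=\varphi^{-1}(S)$ as sets, where $S=\varphi(A\cap B)$.

Choose an ideal $\mathfrak a\subset\OO_T$ with zero set $S$ such that $\mathfrak a\OO_{B'}\subset I\OO_{B'}$. Let $B_e\subset B'$ be defined by $\mathfrak a^e\OO_{B'}$, so that $A'\cap B'\subset B_1$. By the theorem on formal functions in its Mittag-Leffler form \cite[\S4.1]{EGA}, there is an $e\geq1$ such that the two maps
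\[\varphi_\ast\OO_{B_e}\longrightarrow\varphi_\ast\OO_{B_1}\qquad\text{and}\qquad\OO_T\longrightarrow\varphi_\ast\OO_{B_1}\]
have the same image. Write this image as $\OO_T/\mathfrak b$. Finally, choose a closed subscheme $A''\subset Z$ supported on $A$ which contains both $A'$ and $B_e$.

Let $x\in A$, and take a section $s$ of some $N^k$ on $A''$ with $s(x)\neq0$. Since $s|_{B_1}$ extends to $B_e$, it is a global section of $(\OO_T/\mathfrak b)\otimes H^k$. For large $j$ we have $H^1(T,\mathfrak b\otimes H^{jk})=0$, so $s^j|_{B_1}$ lifts to $T$. The pull-back of this lift to $B'$ agrees with $s^j$ on $A'\cap B'$. We obtain a section on $Z$ which does not vanish at $x$.

Let now $x\in B\setminus A$. Then $\varphi(x)\notin S$, so for large $j$ some section of $\mathfrak a\otimes H^j$ does not vanish at $\varphi(x)$. Its pull-back glues with the zero section on $A'$.

Every point of $Z$ thus lies outside the base locus of some power of $N$. By quasi-compactness, a single power is globally generated.
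\end{proof}

\section{The line bundle of bottom differentials}\label{sec:num}

In this section we define $N$ and determine the subvarieties on which it has degree zero.

\subsection{Definition}
Let $W$ be a chart with levels $0,\dots,L$, and let $w\in W$. Let $i$ be the largest index with $t_i(w)=0$, or $i=0$ if there is none. The bottom level of $X_w$ is the part which comes from the levels $\geq i$ of $X_0$. Since $\tau_L/\tau_i$ does not vanish at $w$, the form $\omega/\tau_L$ restricts to a nonzero differential on the normalization of this part. We denote it by $\omega_w^\perp$. It represents the bottom differential at $w$.

\begin{lem}\label{lem:sys}
We have $\sys(\omega_w^\perp)\asymp1$ on $W$. In particular, $\sys(\omega_w)\asymp|\tau_L|$ on $W^\circ$.
\end{lem}

\begin{proof}
Consider a zero of $\omega^\perp_w$ which specializes to level $j$ of $X_0$. By (a), it is the centre of an embedded conical disc for $\omega/\tau_j$, of a radius $c>0$ independent of $w$. For $\omega_w^\perp$ this disc has radius
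\begin{equation}\label{eq:radius}
c\,|\tau_j/\tau_L|\geq c.
\end{equation}
This gives the lower bound.

By Lemma~\ref{lem:zero}, level $L$ of $X_0$ contains a saddle connection. It stays away from the nodes and the poles, so by (a) it persists on the nearby fibres. Its length for $\omega/\tau_L$ remains bounded, which gives the upper bound.
\end{proof}

On an overlap of two charts, the two forms $\omega/\tau_L$ differ over the open stratum by a holomorphic factor. By Lemma~\ref{lem:sys}, this factor and its inverse are bounded, so it extends to a unit. The forms $\omega/\tau_L$ are therefore local generators of an orbifold line bundle $N$ on $M$. It agrees with the tautological bundle $\OO(-1)$ outside $V$. Sufficiently divisible powers of $N$ are ordinary line bundles on $M$, and the invariant sections of any power form a coherent sheaf.

A function $f$ of weight $k$ defines the section
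\[f(\omega)\,\omega^{\otimes k}=f(\omega)\,\tau_L^k\,(\omega/\tau_L)^{\otimes k}\]
of $N^k$ over the open stratum. Lemma~\ref{lem:sys} and the Riemann extension theorem give the following dictionary.

\begin{lem}\label{lem:dict}
The sections of $N^k$ over an open subset of $M$ are the functions $f$ of weight $k$, defined over its intersection with $\PP\HH(\mu)$, for which $|f|\sys^k$ is locally bounded near every point of that subset. Sections $f_0,\dots,f_m$ generate $N^k$ if and only if $\max|f_j|\sys^k$ is also locally bounded away from zero.
\end{lem}

Since $M$ is compact, point i) of Theorem~\ref{thm:main} is equivalent to the semiampleness of $N$.

\subsection{Intersection numbers}
Let $Z\subset M$ be an irreducible subvariety. On a dense Zariski open subset of $Z$ the level graph is constant, and the bottom differential varies holomorphically in a product of strata. Let $\rho(Z)$ be the generic rank on $Z$ of its projectivized period map.

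\begin{prop}\label{prop:num}
Let $m=\dim Z\geq1$. Then $N^m\cdot Z\geq0$, and the inequality is strict if and only if $\rho(Z)=m$.
\end{prop}

\begin{proof}
Define a metric on $N$ by $\|\omega^\perp\|^2=\Phi(\omega^\perp)^{-1}$. Its weight in a chart is
\[\phi(w)=\log\Phi(\omega_w^\perp),\]
which is bounded by Lemma~\ref{lem:sys}. By Lemma~\ref{lem:psh}, it is continuous and plurisubharmonic on each locus of $W$ where the level graph is constant. These properties descend to the finite quotient of the chart, because holomorphic discs lift after a ramified base change.

Let $\widetilde Z\to Z$ be a projective resolution. The induced metric is plurisubharmonic on a dense Zariski open subset $Z^\circ\subset\widetilde Z$, and its weights are bounded near the complement. It therefore extends from $Z^\circ$ to a metric with bounded plurisubharmonic weights on $\widetilde Z$. By \cite{BT}, $(dd^c\phi)^m$ is then a positive measure which does not charge proper analytic subsets. Its total mass is $N^m\cdot Z$, up to a positive normalizing constant.

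Suppose that $\rho(Z)<m$. Locally on $Z^\circ$, away from a proper analytic subset, $\phi$ is the sum of a pluriharmonic function and a function of fewer than $m$ coordinates. Hence the measure vanishes.

Suppose that $\rho(Z)=m$. By Lemma~\ref{lem:psh} and Baire's theorem, there is a nonempty open subset of $Z^\circ$ on which $\phi=\log\sum|z_j|^{-2}$ for one system of period coordinates. There, $dd^c\phi$ is the pull-back of the Fubini--Study form by the map $[z_1^{-1}:\dots:z_d^{-1}]$, which has generic rank $m$. Hence the mass is positive.
\end{proof}

\begin{cor}\label{cor:nef}
The bundle $N$ is nef and its null locus is contained in $V$. An irreducible curve has degree zero if and only if its bottom differential is generically constant up to scale.
\end{cor}

\begin{proof}
Outside $V$ there is only one level. The bottom differential then determines the point of $M$ up to finitely many choices. So $\rho(Z)=\dim Z$ whenever $Z\not\subset V$. The other assertions are the case $m=1$ of Proposition~\ref{prop:num}.
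\end{proof}

We now check the geometric hypothesis of Lemma~\ref{lem:glue}.

\begin{lem}\label{lem:sat}
An irreducible curve $C\subset V_c$ with $N\cdot C=0$ which meets $V_{<c}$ is contained in $V_{<c}$.
\end{lem}

\begin{proof}
Suppose that $C\cap V_{<c}$ is finite and nonempty, and take a chart centred at one of its points. In this chart $V_c=\{t_i=0\}$ for some $i<L$. Lift a branch of $C$ to a disc in $W$. On the punctured disc, $t_i=0$ and $t_j\neq0$ for all $j>i$. By Corollary~\ref{cor:nef}, $\omega_w^\perp$ is there a multiple of one fixed differential. By Lemma~\ref{lem:sys}, the multiplier is bounded.

Assume that a vertical node of $X_0$ joins two levels $\geq i$. By \eqref{eq:neck}, it is smoothed over the punctured disc. One of the pointed components of the bottom level then degenerates as $w\to0$. This is impossible, since these pointed components are constant.

So the components of level $i$ have poles at all their nodes. By Lemma~\ref{lem:zero}, they contain a marked zero. By \eqref{eq:radius}, this zero is the centre of an embedded conical disc for $\omega_w^\perp$ whose radius tends to infinity. The corresponding component of the fixed differential is thus an infinite cone $(\PP^1,z^a\,dz)$. This cone has only two special points, which contradicts stability.
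\end{proof}

\begin{lem}\label{lem:nodal}
No complete curve of $M\setminus V$ consists entirely of singular fibres.
\end{lem}

\begin{proof}
After a finite base change, such a curve carries a family with a distinguished branch of a node. The residue at this branch is a nowhere vanishing linear form on $\OO(-1)=N$. So the curve has degree zero, contrary to Corollary~\ref{cor:nef}.
\end{proof}

\section{Construction of the modular forms}\label{sec:forms}

We first produce sections of $N$ near one boundary divisor. We then prove Theorem~\ref{thm:main} and deduce Theorem~\ref{thm:BB} from it.

\subsection{Completing the small part of a surface}

\begin{prop}\label{prop:cap}
Let $\Gamma$ be a graph with two levels and no horizontal edge. Suppose that point i) of Theorem~\ref{thm:main} holds for the signatures $\mu_\nu$ of its lower vertices. Then some power of $N$ is generated by finitely many sections defined on a neighbourhood of $D_\Gamma$ in the classical topology. In particular, $N$ is semiample along $D_\Gamma$.
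\end{prop}

\begin{proof}
For each lower vertex $\nu$, choose functions $f_{\nu,\alpha}$ on $\HH(\mu_\nu)$ satisfying \eqref{eq:corona}. We may assume that they are invariant under relabelling poles of equal order. Indeed, replace each function by the elementary symmetric functions $e_j$ of its relabelled copies. The maximum of the $|e_j|^{1/j}$ is comparable to the largest modulus of a copy, so \eqref{eq:corona} is preserved after taking suitable powers. We may also assume that all the $f_{\nu,\alpha}$ have the same sufficiently divisible weight $k$. The lower vertices themselves are distinguished by their labelled zeros.

\smallskip
\emph{Construction in a chart.}
Let $W$ be a chart centred at a point of $D_\Gamma$, in which $D_\Gamma=\{t_i=0\}$. The edges of $\Gamma$ correspond to the nodes of $X_0$ which join a level $<i$ to a level $j\geq i$. For $w\in W^\circ$, such a node opens into the annulus $|h|/\varepsilon<|v|<\varepsilon$ of \eqref{eq:neck}.

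Discard the upper part of $X_w$, and extend each of these annuli to the full disc $|v|<\varepsilon$, equipped with the same form
\[\tau_j\,(v^{-\kappa}+r)\,\frac{dv}{v}.\]
In flat terms, we attach a polar part of order $\kappa+1$ whose residue is dictated by the period of $\omega_w$ around the annulus. This residue may vary with $w$, which is why the $f_{\nu,\alpha}$ are needed on the whole of $\HH(\mu_\nu)$. No zero is created, because $|r|\varepsilon^\kappa<1$.

The connected components of the result are differentials $\widehat\omega_{\nu}(w)\in\HH(\mu_\nu)$, which depend holomorphically on $w\in W^\circ$. The proof of Lemma~\ref{lem:sys} only uses neighbourhoods of the zeros and of one saddle connection of level $L$. It therefore applies to the completed surfaces and gives
\[\min_\nu\sys\big(\widehat\omega_\nu(w)\big)\asymp|\tau_L|.\]
Set $F_{\nu,\alpha}(\lambda\omega_w)=\lambda^{-k}f_{\nu,\alpha}(\widehat\omega_\nu(w))$. By \eqref{eq:corona} for the $\mu_\nu$,
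\[\max_{\nu,\alpha}|F_{\nu,\alpha}(\omega_w)|\asymp|\tau_L|^{-k}\asymp\sys(\omega_w)^{-k}.\]
As in Lemma~\ref{lem:dict}, the $F_{\nu,\alpha}$ extend to sections which generate $N^k$ on $W$.

\smallskip
\emph{Independence of the choices.}
Let $y\in W$ be a point where $t_i$ is the only vanishing boundary coordinate. The same construction, applied to $\omega/\tau_i$, extends the family $\widehat\omega_\nu/\tau_i$ holomorphically to a neighbourhood of $y$. Its value at $y$ is the lower component $\nu$ of $X_y$.

Every relative cycle of this component can be represented away from small discs around its nodes, and then transported to the nearby fibres $X_w$. On the transported cycle, $\widehat\omega_\nu(w)$ and $\omega_w$ have the same period. Since periods are local coordinates on $\HH(\mu_\nu)$, the differential $\widehat\omega_\nu(w)/\tau_i$ is the unique small deformation of the lower component with these periods.

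This description does not involve the chart or the coordinates $u,v$. A different normalization of $\omega/\tau_i$ rescales the completed surface by the same factor, and the labels of the new poles do not affect $f_{\nu,\alpha}$. So the germ of the section $F_{\nu,\alpha}$ at $y$ is independent of all choices.

Such points $y$ are dense in $D_\Gamma$. By the identity theorem, the sections built in two charts have the same germ at every common point of $D_\Gamma$. For the same reason, they are invariant under the orbifold groups. They thus define sections on a neighbourhood of the compact set $D_\Gamma$, and these generate $N^k$. Their restrictions to any closed subscheme supported in $D_\Gamma$ are algebraic, which proves the last assertion.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We prove that $N$ is semiample by induction on $\chi(\mu)$. Every lower vertex of a graph $\Gamma$ satisfies $\chi(\mu_\nu)\leq c(\Gamma)<\chi(\mu)$. By the induction hypothesis and Proposition~\ref{prop:cap}, $N$ is semiample along every $D_\Gamma$. When $\chi(\mu)=1$ there is no such graph, and no hypothesis is used.

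Each $V_c$ is a disjoint union of divisors $D_\Gamma$, so $N$ is semiample along $V_c$. By Lemma~\ref{lem:sat}, we may apply Lemma~\ref{lem:glue} to $A=V_{<c}$ and $B=V_c$, successively for $c=1,2,\dots$. Hence $N$ is semiample along $V$. By Corollary~\ref{cor:nef}, $N$ is nef with null locus contained in $V$. Theorem~\ref{thm:birkar} now shows that $N$ is semiample. Point i) follows from Lemma~\ref{lem:dict}.

Let $\pi\colon M\to Y(\mu)$ be the morphism with connected fibres defined by a large and divisible power of $N$. Its target is normal and projective, and $N^{k_0}=\pi^\ast H$ for some $k_0\geq1$ and some ample line bundle $H$. The curves contracted by $\pi$ are those of degree zero, which are described in Corollary~\ref{cor:nef}. They all lie in $V$. So each point of $M\setminus V$ is an entire fibre of $\pi$. By Zariski's main theorem, $\pi$ maps $M\setminus V$ isomorphically onto $Y(\mu)\setminus\pi(V)$.
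\end{proof}

\subsection{Holomorphic differentials}

\begin{proof}[Proof of Theorem~\ref{thm:BB}]
Here $p=0$. We restrict $\pi$ to the component of $M$ containing $\PP\HH$, and write it $\pi\colon M\to Y$. Thus $\PP\HH^{\st}=M\setminus V\cong Y\setminus\pi(V)$. We prove iii) for this variety $Y$, and then identify it with $\Proj R(\HH)$.

Let $D$ be an irreducible component of some $D_\Gamma$. At a general point of $D$, the upper components carry nonzero holomorphic differentials, so they have positive genus. The projectivized upper level therefore moves in a space of positive dimension. It can be deformed while the bottom differential is kept fixed, because the global residue condition of \cite{BCGGM} involves only $\Gamma$ and the residues of the lower level. Hence $\rho(D)<\dim D$. By Proposition~\ref{prop:num}, $N^{\dim D}\cdot D=0$, and so $\dim\pi(D)<\dim D$. Thus $\pi(V)$ has codimension at least two.

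Every holomorphic differential has a cylinder \cite{Ma}. Stretching it shows that the nodal locus is nonempty. Let $\delta\subset M$ be its closure, which is given in the charts by $\prod q_e=0$. If $\pi(V)$ had codimension at least three, a general curve cut out on the divisor $\pi(\delta)$ by hyperplanes would avoid $\pi(V)$. This contradicts Lemma~\ref{lem:nodal}, so the codimension is exactly two.

Now start from a general point of $D$ and stretch a cylinder of the upper level. We obtain a path in $D$ which accumulates on $\delta$ and has constant bottom differential. The morphism defined on $D$ by the sections $F_{\nu,\alpha}$ of Proposition~\ref{prop:cap} is constant along this path. This morphism contracts the same curves as $\pi$, so $\pi$ is constant along the path as well. Hence $\pi(D)\subset\pi(\delta)$, which completes iii).

Let $f$ be a modular form of weight $k$. By Lemmas~\ref{lem:sys} and~\ref{lem:dict}, it is a section of $N^k$ on $M\setminus V$. So $f^{k_0}$ is a holomorphic section of $H^k$ on $Y\setminus\pi(V)$. As $Y$ is normal and $\pi(V)$ has codimension two, this section extends to $Y$. Pulling it back to $M$ and applying Lemma~\ref{lem:dict} gives i).

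It follows that the modular forms of weight $k$ are exactly the global sections of $N^k$ on $M$. Therefore
\[R(\HH)=\bigoplus_{k=0}^{k_0-1}\ \bigoplus_{j\geq0}H^0\big(Y,\pi_\ast N^k\otimes H^j\big).\]
The summand $k=0$ is the section ring of $H$. It is finitely generated and its $\Proj$ is $Y$. Each other summand is a finite module over it, since $\pi_\ast N^k$ is coherent. This proves ii).
\end{proof}

\section{Applications}\label{sec:appl}

We keep the notation of the last proof.

\subsection{Complete curves}

\begin{proof}[Proof of Proposition~\ref{prop:curves}]
Let $\Sigma\subset Y$ be the union of $\pi(V)$ and of the locus of curves in $\PP\HH^{\st}$ with at least two nodes. It is closed and disjoint from $\PP\HH$. It has codimension two, by Theorem~\ref{thm:BB} and because the parameters $q_e$ are independent coordinates.

Blow up $Y$ at the given points of $\PP\HH$. The result is an irreducible projective variety, in which the preimage of $\Sigma$ still has codimension two. By Bertini's theorem, $\dim Y-1$ general hyperplane sections cut out an irreducible curve which avoids this preimage. By ampleness, the curve meets the exceptional divisor over each given point. Its image in $Y$ is a complete curve of $\PP\HH^{\st}$ through these points, and its singular fibres have one node. This node is a simple pole of the differential. By the residue theorem it is not separating, so these fibres are irreducible. This proves i).

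The nodal locus is the support of an effective $\mathbf Q$-Cartier divisor on $\PP\HH^{\st}$. If an irreducible complete subvariety of dimension at least two met it, the intersection would contain a complete curve. This contradicts Lemma~\ref{lem:nodal} and proves ii).
\end{proof}

\subsection{Algebraicity}

\begin{proof}[Proof of Proposition~\ref{prop:chow}]
The complement of $\PP\HH^{\st}$ in the normal projective variety $Y$ has codimension two. Holomorphic and meromorphic functions extend across it, by the extension theorems of Riemann and Levi. Analytic hypersurfaces extend by the theorem of Remmert and Stein. The assertions then follow from the compactness of $Y$ and from Chow's theorem.
\end{proof}

\end{document}
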